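\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Bsl}{{\bf SL}}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}

\begin{document}

\title[Generic lattices with a large inhomogeneous minimum]{Algebraically generic lattices with a large inhomogeneous minimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$ and $\epsilon>0$. We construct unimodular lattices in $\R^n$, outside any prescribed countable union of proper subvarieties, whose inhomogeneous minimum is at least $(1-\epsilon)2^{-n}$. Their orbits under the full diagonal group are neither dense nor regular, contrary to an expectation of Lindenstrauss and Shapira. The construction also shows that the inhomogeneous Littlewood conjecture fails for any number of forms and variables, on a set of positive Hausdorff dimension of matrices with algebraically independent entries.
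\end{abstract}
\maketitle

\section{Introduction}

\subsection{Inhomogeneous minima and related questions}

Let $G=\Bsl(n,\R)$ and $\Gamma=\Bsl(n,\Z)$. The map $g\Gamma\mapsto g\Z^n$ identifies $G/\Gamma$ with the space of unimodular lattices of $\R^n$. Put $N(w)=w_1\cdots w_n$ for $w\in\R^n$. The {\em inhomogeneous minimum} of a lattice $\Lambda$ is
$$\mu(\Lambda)=\sup_{h\in\R^n}\ \inf_{w\in\Lambda}|N(w-h)|.$$
It is invariant under the group $A\subset G$ of diagonal matrices with positive entries. One has $\mu(\Z^n)=2^{-n}$, and Minkowski's conjecture is the statement that no lattice has a larger minimum. Our concern is the set of lattices for which $\mu$ is not zero.

When $n=2$, this is the whole space, by a theorem of Davenport \cite{dav} extending work of Khintchine \cite{khi}. When $n\geq 3$, Shapira \cite{sha}, answering a question of Cassels, proved that $\mu(\Lambda)=0$ as soon as the orbit $A\Lambda$ is dense, and so for almost every $\Lambda$. The familiar exceptions have an algebraic origin: lattices coming from totally real number fields, direct sums of exceptions of lower dimension, and a family found in \cite{sha} whose parameters satisfy rational linear relations.

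Following \cite{ls}, call the orbit $A\Lambda$ {\em regular} if $\overline{A\Lambda}=L\Lambda$ for some closed subgroup $L$ of $G$ containing $A$. Margulis \cite{mar} had conjectured that irregular orbits are always explained by a rank one factor. Maucourant \cite{mau} disproved this for certain subgroups of $A$. Examples for $A$ itself were then given in \cite{sha,ls}, and examples in other groups by Tomanov \cite{tom}. The examples of \cite{sha,ls} are again confined to countably many proper subvarieties, and Lindenstrauss and Shapira \cite[Section 1.1]{ls} expected a positive answer to the following question.

\begin{question}\label{qls}
Let $n\geq 3$. Is there a countable union $W$ of proper subvarieties of $G$ such that for every $g\notin W$, the $A$-orbit of $g\Z^n$ is regular, or even dense?
\end{question}

By a subvariety we mean the set of common zeros in $G$ of a family of real polynomials in the matrix entries. Density would imply that $\mu(g\Z^n)=0$ for every $g\notin W$.

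\subsection{Statement of the results}

We show that no countable family of algebraic conditions can account for the positivity of $\mu$, nor even for its being almost as large as $\mu(\Z^n)$. For an integer $b\geq 2$, let $V_b$ be the set of vectors of $\Z^n$ having no coordinate divisible by $b$.

\begin{thm}\label{main}
Let $n\geq 3$, $b\geq 2$ and $0<\epsilon<1$, and let $W$ be a countable union of proper subvarieties of $G$. There exists $g\in G\setminus W$ such that
\begin{equation}\label{mainineq}
|N(gv)|\geq 1-\epsilon\quad\text{for all } v\in V_b.
\end{equation}
Moreover, the image in $A\backslash G$ of the set of such $g$ has Hausdorff dimension at least $1/20$.
\end{thm}

Since $\frac12V_2$ is a translate of $\Z^n$, the case $b=2$ gives
$$\mu(g\Z^n)\geq (1-\epsilon)2^{-n}.$$
One may take for $W$ the union of all proper subvarieties defined over $\Q$, so that every algebraic relation over $\Q$ between the entries of $g$ follows from $\det g=1$. The value $1/20$ has not been optimized.

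As a consequence, both forms of Question \ref{qls} have a negative answer.

\begin{thm}\label{orbits}
Let $n\geq 3$, and let $W$ be a countable union of proper subvarieties of $G$. There exists $g\in G\setminus W$ such that the $A$-orbit of $g\Z^n$ is not regular, and in particular not dense. The image in $A\backslash G$ of the set of such $g$ has Hausdorff dimension at least $1/20$.
\end{thm}

The matrices $g$ are described in Section \ref{sketch} and their properties are established in Section \ref{proofmain}. Theorem \ref{orbits} is deduced in Section \ref{prooforbits}.

\subsection{The inhomogeneous Littlewood problem}

The construction can be carried out inside a unipotent subgroup of $G$, where it answers a question of Diophantine approximation. Write $\|\xi\|$ for the distance from $\xi\in\R$ to $\Z$.

\begin{question}\label{qlit}
Let $\Theta$ be a real $m\times\ell$ matrix with rows $\Theta_1,\dots,\Theta_m$, where $m+\ell\geq 3$. Assume that $1$ and the entries of $\Theta$ are linearly independent over $\Q$. Is it true that for every $\gamma\in\R^m$,
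$$\inf_{a\in\Z^\ell\setminus\{0\}}\ \prod_{j=1}^{\ell}\max(1,|a_j|)\prod_{i=1}^m\|\Theta_ia-\gamma_i\|=0\ ?$$
\end{question}

For a pair of numbers this problem was posed by Bugeaud \cite{bu1,bu2}, and the case $(m,\ell)=(2,1)$ is known as the inhomogeneous Littlewood conjecture \cite{cj}. When $\ell=1$ or $m=1$, the conclusion holds for almost every $\Theta$ \cite{sha}, and also if $1$ and the entries of $\Theta$ form a basis of a real number field \cite{ls}. It fails if these numbers span a $\Q$-vector space of dimension at most $2$ \cite{sha}.

Very recently Moshchevitin \cite{mos} disproved the case $(m,\ell)=(2,1)$. He gave explicit pairs of Liouville numbers that satisfy inequality (\ref{litineq}) below, with $1,\Theta_1,\Theta_2$, and also the shifts if one wishes, linearly independent over $\Q$. This does not settle the problem for larger $m$, since each further form makes the product smaller. As far as we know, all the other cases were open.

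\begin{thm}\label{littlewood}
Let $m,\ell\geq 1$ and $0<\epsilon<1$.
\begin{enumerate}
\item There is a set of $m\times \ell$ matrices $\Theta$, of Hausdorff dimension at least $1/20$, with the following property. For some $\gamma\in\R^m$, the $m\ell+m$ entries of $\Theta$ and $\gamma$ are algebraically independent over $\Q$, and
\begin{equation}\label{litineq}
\prod_{j=1}^{\ell}\Big|a_j-\frac12\Big|\ \prod_{i=1}^m\|\Theta_ia-\gamma_i\|\geq\frac{1-\epsilon}{2^{m+\ell}}\quad\text{for all } a\in\Z^\ell.
\end{equation}
\item For each integer $b\geq 2$ there is a set of vectors $\alpha\in\R^m$, of Hausdorff dimension at least $1/20$, whose coordinates are algebraically independent over $\Q$ and satisfy
$$|a|\cdot\|a\alpha_1\|\cdots\|a\alpha_m\|\geq(1-\epsilon)b^{-m}\quad\text{for all } a\in\Z\setminus b\Z.$$
\end{enumerate}
\end{thm}

As $|a_j-\frac12|\leq\frac32\max(1,|a_j|)$, Question \ref{qlit} has a negative answer for all $m$ and $\ell$. Taking $a=0$ shows that the constant $2^{-m-\ell}$ is the best possible. The dimension bound is new also for $(m,\ell)=(2,1)$. Part (2) may be compared with the theorem of Einsiedler, Katok and Lindenstrauss \cite{ekl}, by which the exceptions to Littlewood's conjecture, where all $a\neq 0$ are allowed, form a set of dimension zero. We obtain nothing about that conjecture itself.

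Theorem \ref{littlewood} is proved in Section \ref{prooflit}.

\section{Sketch of proof of Theorem \ref{main}}\label{sketch}

We start from the idea of \cite{mau}, which is to let the factors of a system take turns, one being held in place whenever the other is free. In the toral example \cite[Theorem 2]{mau}, this is achieved by lacunary series with interlaced exponents, a device which recalls Khintchine's singular vectors \cite{khi}. The numbers of \cite{mos} are series of the same kind. We share with \cite{mos} the use of half-integers, and of a lower bound that passes from one rational approximation to the next with a summable loss.

Here the turns are taken by all the pairs of coordinates of $\R^n$, whose root subgroups do not commute. Two new ingredients deal with this. Each pair gets its own modulus, and moves trivially modulo the moduli of the others. In addition, the lower bound is required not only on the current lattice but on a finite family of degenerations of it.

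\subsection{The congruence setup}

Fix $n\geq 2$ and $b\geq 2$. A {\em state} $\sigma$ consists, for each unordered pair $e=\{i,j\}$ of distinct indices, of an integer $q_e\geq 1$ and a set of the form
\begin{equation}\label{defC}
C_e=\{w\in\Z^n\;:\;w_j+kw_i\equiv t \bmod q_e\},\qquad \gcd(k,q_e)=1.
\end{equation}
We require that $b$ and the $q_e$ be pairwise coprime. Since $k$ is invertible modulo $q_e$, the set $C_e$ can be written in this form for either ordering of $e$. Once the ordering is chosen, $C_e$ determines $k$ and $t$ modulo $q_e$. The constants $t$ are needed only for the shifts in Theorem \ref{littlewood}; for Theorem \ref{main} they are all zero.

Enlarge $C_e$ to
$$Z_e=C_e\cup\{w\in\Z^n: q_e\mid w_i\}\cup\{w\in\Z^n: q_e\mid w_j\},$$
and put
$$Q(\sigma)=\prod_eq_e,\qquad C(\sigma)=V_b\cap\bigcap_eC_e,\qquad Z(\sigma)=V_b\cap\bigcap_eZ_e.$$
The quantity we shall keep under control is
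$$\lambda(\sigma)=\inf_{w\in Z(\sigma)}\frac{|N(w)|}{Q(\sigma)}.$$
The initial state $\sigma_0$ has all $q_e=1$. Thus $C(\sigma_0)=Z(\sigma_0)=V_b$ and $\lambda(\sigma_0)=1$.

\subsection{Moving one pair}\label{move}

Let $\sigma$ be a state and $(i,j)$ an ordered pair of distinct indices. Write
$$e=\{i,j\},\qquad q=q_e,\qquad D=bQ(\sigma),\qquad M=D/q.$$
Choose integers $k>0$ and $t$ which satisfy (\ref{defC}) and are both divisible by $M$. Since $\gcd(q,M)=1$, this amounts to prescribing each of $k$ and $t$ modulo $D$. Choose also a positive multiple $K$ of $M$, and put
$$q'=q+kK,\qquad C'_e=\{w\in\Z^n\;:\;w_j+kw_i\equiv t\bmod q'\}.$$
Since $q'\equiv q$ modulo $k$ and modulo $M$, the integer $q'$ is prime to both. Replacing $(q,C_e)$ by $(q',C'_e)$ therefore gives a new state $\sigma'$.

Let $T$ be the affine map of $\R^n$ that changes only the $i$-th coordinate, by
\begin{equation}\label{defT}
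(Tw)_i=w_i+K\,\frac{w_j+kw_i-t}{q}=\frac{q'}{q}\Big(w_i+\frac{K}{q'}(w_j-t)\Big).
\end{equation}
We will see that $T$ sends $C(\sigma)$ into $C(\sigma')$ (Lemma \ref{transport}), and that the move costs very little in $\lambda$ when $k$ and $K$ are large (Lemma \ref{loss}).

\subsection{Taking turns}\label{turns}

Let $u_{ij}(s)=I+sE_{ij}$ denote the elementary matrices. Let $\mathcal E$ be a nonempty set of ordered pairs of distinct indices, and $H$ the group generated by the $u_{ij}(s)$ with $(i,j)\in\mathcal E$ and $s\in\R$. We assume that $H$ is closed, as it plainly is in the two cases we use. Fix a sequence $(i_r,j_r)_{r\geq 1}$ in $\mathcal E$ that takes every value infinitely often.

Let $B_1\geq 16b$ be a large integer, and $B_{r+1}=4B_r^5$. Our parameters are two sequences
$$\omega\in\Omega=\prod_{r\geq1}\{0,\dots,B_r-1\},\qquad \tau\in\prod_{r\geq 1}\{0,1\}.$$
Both spaces carry the product of the uniform probability measures.

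We pass from $\sigma_{r-1}$ to $\sigma_r$ by moving the pair $(i_r,j_r)$, as follows. Suppose that $D=bQ(\sigma_{r-1})\leq B_r$, which is true for $r=1$. Let $k_0\in[B_r^2,B_r^2+D)$ and $t_0\in[0,D)$ be the integers in the prescribed classes modulo $D$. Take
$$k=k_0+\omega_rD,\qquad t=t_0+\tau_rD,$$
and let $K$ be the least multiple of $M$ with $K\geq B_r^2$. Then
\begin{equation}\label{sizes}
qM=D\leq B_r,\qquad B_r^2\leq k,K\leq 2B_r^2-1,\qquad 0\leq t\leq 2B_r.
\end{equation}
Hence $q'/q\leq 1+kK\leq 4B_r^4$, so $bQ(\sigma_r)\leq B_{r+1}$ and the process continues. The numbers $q,k,K$ of each step do not depend on $\tau$. If $\tau=0$, then $t=0$ at every step.

Let $T_r$ be the map (\ref{defT}) of step $r$. Put $\Delta_0=I$, and let $\Delta_r$ be the diagonal matrix obtained from $\Delta_{r-1}$ by multiplying the $i_r$-th entry by $q'/q$. Then $\det\Delta_r=Q(\sigma_r)$. Define a matrix $g_r$ and a vector $h_r$ by
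\begin{equation}\label{defg}
g_rv-h_r=\Delta_r^{-1}T_r\cdots T_1v\qquad(v\in\R^n).
\end{equation}
Finally, if $g$ is a matrix with nonzero diagonal entries, let $\pi(g)$ be the matrix with entries $g_{ij}/g_{ii}$. The outcome of the construction is the following.

\begin{prop}\label{construction}
Let $0<\epsilon<1$, and let $B_1$ be large enough. Then $g_r$ converges to a matrix $g(\omega)\in H$, and $h_r$ to a vector $h(\omega,\tau)$, with $h(\omega,0)=0$. They have the following properties.
\begin{enumerate}
\item $|N(g(\omega)v-h(\omega,\tau))|\geq 1-\epsilon$ for all $\omega$, $\tau$ and all $v\in V_b$.
\item If a polynomial $P$ does not vanish identically on $H$, then $P(g(\omega))\neq0$ for almost every $\omega$.
\item If $S\subset\Omega$ has full measure, then $\pi(g(S))$ has Hausdorff dimension at least $1/20$.
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{main}}\label{proofmain}

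\subsection{An inequality in the plane}

A move is essentially two steps of a continued fraction. The first lemma compares the product of the two new coordinates with the products of coordinates met along the way.

\begin{lem}\label{plane}
Let $B\geq 16$ and $\eta=2/\sqrt B$. Let $q,M,k,K$ be positive integers and $t$ an integer, with $qM\leq B$, $k,K\geq B^2$ and $|t|\leq 2B$. Let $x,z$ be nonzero integers, and put
$$q'=q+kK,\qquad x'=x+Kz,\qquad y=qz-kx+t.$$
Then
$$\frac{|x'y|}{q'}\geq(1-\eta)^3\min\Big(M,\ |xz|,\ |x'z|,\ \frac{|xy|}{q}\Big).$$
\end{lem}

\begin{proof}
The hypotheses give $\eta^2k\geq 4B$, $\eta^2K\geq 4B$, $|t|\leq\eta k/2$ and $q\leq \eta kK$. By the last inequality, $kK\geq(1-\eta)q'$. It is therefore enough to show that $|x'y|$ is at least $(1-\eta)^2kK$ times one of the four numbers in the minimum.

{\em First case: $|x|>\eta K|z|$.} Then
$$\eta k|x|\geq\eta^2kK|z|\geq 4B|z|\geq q|z|+|t|,$$
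so $|y|\geq(1-\eta)k|x|$. If $|x'|\leq\eta K$, then $|x|\geq K|z|-\eta K\geq(1-\eta)K|z|$, and
$$|x'y|\geq(1-\eta)^2kK\,|x'z|.$$
If $|x'|>\eta K$, then since also $|x|>\eta K$,
$$|x'y|\geq(1-\eta)kK\cdot\eta^2K\geq(1-\eta)kK\,M.$$

{\em Second case: $|x|\leq\eta K|z|$ and $q|z|+|t|\leq\eta k|x|$.} Then $|x'|\geq(1-\eta)K|z|$ and $|y|\geq(1-\eta)k|x|$, so
$$|x'y|\geq(1-\eta)^2kK\,|xz|.$$

{\em Third case: $|x|\leq\eta K|z|$ and $q|z|+|t|>\eta k|x|$.} Again $|x'|\geq(1-\eta)K|z|$, and now $q|z|>\eta k/2$. If $|y|\leq\eta k/2$, then $q|z|\geq k|x|-|y|-|t|\geq(1-\eta)k|x|$, and
$$|x'y|\geq(1-\eta)^2kK\,\frac{|xy|}{q}.$$
If $|y|>\eta k/2$, then
$$|x'y|\geq(1-\eta)K\cdot\frac{\eta k}{2q}\cdot\frac{\eta k}{2}\geq(1-\eta)kK\,\frac Bq\geq(1-\eta)kK\,M.$$
This covers all possibilities.
\end{proof}

\subsection{The effect of a move}

We use the notation of Section \ref{move}. The integer $M$ is divisible by $b$ and by every $q_f$ with $f\neq e$. Consequently, whether an integer vector belongs to $V_b$, or to $C_f$ or $Z_f$ for $f\neq e$, depends only on its class modulo $M$.

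\begin{lem}\label{transport}
The map $T$ sends $C(\sigma)$ into $C(\sigma')$.
\end{lem}

\begin{proof}
Let $w\in C(\sigma)$. Then $z=(w_j+kw_i-t)/q$ is an integer and $(Tw)_i=w_i+Kz$. So $Tw$ is an integer vector congruent to $w$ modulo $M$. It lies in $C'_e$ because
$$w_j+k(w_i+Kz)-t=qz+kKz=q'z.$$
By the remark above, it satisfies all the other conditions defining $C(\sigma')$.
\end{proof}

\begin{lem}\label{loss}
Assume that $B\geq 16$, $D\leq B$, $k,K\geq B^2$ and $|t|\leq 2B$, and let $\eta=2/\sqrt B$. Then
$$\lambda(\sigma')\geq(1-\eta)^3\min(1,\lambda(\sigma)).$$
\end{lem}

\begin{proof}
Let $w\in Z(\sigma')$. Write $x'=w_i$ and $y=w_j$, and let $R$ be the absolute value of the product of the other coordinates. We have $R\geq 1$, since $w\in V_b$. Put
$$\kappa=\min(1,\lambda(\sigma))\,\frac{Q(\sigma)}{qR}.$$
Since $Q(\sigma')/q'=Q(\sigma)/q$, what we have to prove is $|x'y|/q'\geq(1-\eta)^3\kappa$.

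Call a pair of integers $(\xi,\zeta)$ a {\em substitute} if $(\xi,\zeta)\equiv(x',y)$ modulo $M$, and if $q$ divides at least one of $\xi$, $\zeta$ and $\zeta+k\xi-t$. If we replace $(w_i,w_j)$ by a substitute, the resulting vector lies in $Z_e$ and is congruent to $w$ modulo $M$. So it lies in $Z(\sigma)$. It follows that every substitute satisfies
\begin{equation}\label{subst}
\xi\zeta\neq0\qquad\text{and}\qquad |\xi\zeta|/q\geq\kappa.
\end{equation}

Suppose that $q'$ divides $x'$. Since $q'\equiv q$ modulo $M$, the pair $(qx'/q',y)$ is a substitute, and (\ref{subst}) gives $|x'y|/q'\geq\kappa$. If $q'$ divides $y$, we use $(x',qy/q')$ in the same way.

The remaining possibility is $w\in C'_e$. Define integers $z$ and $x$ by
$$y+kx'-t=q'z,\qquad x=x'-Kz.$$
Then $y+kx-t=qz$. As $M$ divides $K$, $k$ and $t$, we have $x\equiv x'$ and $qz\equiv y$ modulo $M$. Hence the three pairs
$$(x,qz),\qquad(x',qz),\qquad(x,y)$$
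are substitutes. By (\ref{subst}), $x$ and $z$ are nonzero, and each of $|xz|$, $|x'z|$ and $|xy|/q$ is at least $\kappa$. Also $M=bQ(\sigma)/q\geq\kappa$. Lemma \ref{plane} now gives the required inequality.
\end{proof}

\subsection{Convergence and separation}

We return to the notation of Section \ref{turns}. Vectors are measured in the Euclidean norm and matrices in the operator norm. In this subsection all implied constants are absolute.

Consider step $r$. Write $(i,j)=(i_r,j_r)$ and $\Delta_{r-1}=\mathrm{diag}(d_1,\dots,d_n)$. The entries $d_p$ are at least $1$ and their product is $Q(\sigma_{r-1})$, so they all lie in $[1,D]$. By (\ref{defT}), the map $\Delta_r^{-1}T_r\Delta_{r-1}$ adds $K(d_jw_j-t)/(q'd_i)$ to $w_i$, and fixes the other coordinates. Denoting by ${\bf e}_i$ the $i$-th basis vector, we obtain $g_0=I$, $h_0=0$ and
\begin{equation}\label{recursion}
g_r=u_{ij}(s_r)g_{r-1},\qquad h_r=u_{ij}(s_r)h_{r-1}+c_r{\bf e}_i,
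\end{equation}
where
\begin{equation}\label{defs}
s_r=\frac{d_j}{d_i}\cdot\frac1{k+q/K},\qquad c_r=\frac{t}{d_i}\cdot\frac1{k+q/K}.
\end{equation}
From (\ref{sizes}) we get
\begin{equation}\label{small}
B_r^2\leq k+q/K\leq 2B_r^2,\qquad 0<s_r\leq 1/B_r,\qquad 0\leq c_r\leq 2/B_r.
\end{equation}
It follows that $g_r$ and $h_r$ are bounded and converge uniformly, with
\begin{equation}\label{tail}
g(\omega)=g_r+O(1/B_{r+1}),\qquad h(\omega,\tau)=h_r+O(1/B_{r+1})\qquad(r\geq0).
\end{equation}
The matrix $g(\omega)$ belongs to $H$, is independent of $\tau$, depends continuously on $\omega$, and equals $I+O(1/B_1)$. If $\tau=0$ then all the $c_r$ vanish, so $h(\omega,0)=0$.

\begin{lem}\label{separation}
Suppose that $\omega$ and $\omega'$ first differ at the index $r$. There is a real number $s$ such that
$$\frac1{4B_r^4}\leq|s|\leq\frac1{B_r},\qquad g(\omega')=u_{i_rj_r}(s)g(\omega)+O(|s|/B_r).$$
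If $B_1$ is large enough, the distance from $\pi(g(\omega))$ to $\pi(g(\omega'))$ is at least $1/(8B_r^4)$.
\end{lem}

\begin{proof}
The two constructions agree before step $r$. At step $r$ they have the same $q$, $K$, $d_i$ and $d_j$, while their values of $k$ differ by at least $D$. Put $s=s_r(\omega')-s_r(\omega)$. By (\ref{defs}) and (\ref{small}),
$$\frac1{B_r}\geq|s|\geq\frac1D\cdot\frac{D}{(2B_r^2)^2}=\frac1{4B_r^4}.$$
We have $g_r(\omega')=u_{ij}(s)g_r(\omega)$ and $1/B_{r+1}\leq|s|/B_r$, so the first assertion follows from (\ref{tail}).

For $g=g(\omega)$, the $(i,j)$ entry of $\pi(u_{ij}(s)g)-\pi(g)$ is
$$\frac{g_{ij}+sg_{jj}}{g_{ii}+sg_{ji}}-\frac{g_{ij}}{g_{ii}}
=s\,\frac{g_{ii}g_{jj}-g_{ij}g_{ji}}{g_{ii}(g_{ii}+sg_{ji})}=s\,\big(1+O(1/B_1)\big).$$
Replacing $u_{ij}(s)g$ by $g(\omega')$ changes this entry by $O(|s|/B_r)$. For large $B_1$ the result is at least $|s|/2$ in absolute value.
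\end{proof}

\subsection{Avoiding subvarieties}

The next lemma will be applied twice, so we state it abstractly. The set $\mathcal E$, the group $H$ and the sequence $(i_r,j_r)$ are as in Section \ref{turns}, for matrices of any size.

\begin{lem}\label{generic}
Let $\Sigma=\prod_{r\geq1}F_r$ be a product of finite sets with at least two elements each, with the product of the uniform measures. Let $\phi:\Sigma\rightarrow H$ be continuous, and let $\delta_r\rightarrow 0$. Assume that whenever $\omega,\omega'\in\Sigma$ first differ at the index $r$, there is $s$ with $0<|s|\leq\delta_r$ such that $\phi(\omega')$ is within distance $\delta_r|s|$ of $u_{i_rj_r}(s)\phi(\omega)$. Then for every polynomial $P$ not vanishing identically on $H$, the set
$$S_P=\{\omega\in\Sigma\;:\;P(\phi(\omega))=0\}$$
has measure zero.
\end{lem}

\begin{proof}
For a polynomial $P$ and $(i,j)\in\mathcal E$, define the polynomial
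$$X_{ij}P(g)=\frac{d}{ds}\Big|_{s=0}P(u_{ij}(s)g).$$
We first show that for any $P$, almost every $\omega\in S_P$ belongs to $S_{X_{ij}P}$.

By the martingale convergence theorem, for almost every $\omega\in S_P$ the relative measure of $S_P$ in the cylinder defined by $\omega_1,\dots,\omega_{r-1}$ tends to $1$. The subcylinder defined by $\omega_1,\dots,\omega_r$ has relative measure at most $1/2$. So for every large $r$, there is $\omega'\in S_P$ which first differs from $\omega$ at the index $r$. Take such an $r$ with $(i_r,j_r)=(i,j)$. As $\phi(\Sigma)$ is compact, Taylor's formula gives
$$0=P(\phi(\omega'))-P(\phi(\omega))=s\,X_{ij}P(\phi(\omega))+O(\delta_r|s|),$$
with a constant independent of $r$. Dividing by $s$ and letting $r\rightarrow\infty$ along these indices, we get $X_{ij}P(\phi(\omega))=0$.

Now suppose that $S_P$ has positive measure. There are countably many words in the operators $X_{ij}$. By repeated use of the previous step, there is a point $g=\phi(\omega)\in H$ at which $P$ and its images under all these words vanish. Let $u_1,\dots,u_p$ be any sequence of the one-parameter groups $u_{ij}$, $(i,j)\in\mathcal E$. The partial derivatives at $0$ of the polynomial
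$$(\xi_1,\dots,\xi_p)\mapsto P(u_1(\xi_1)\cdots u_p(\xi_p)g)$$
are values at $g$ of such images, so this polynomial is zero. Hence $P$ vanishes on $Hg=H$.
\end{proof}

\subsection{Proof of Proposition \ref{construction}}

The limits have been constructed above. By (\ref{sizes}), Lemma \ref{loss} applies at step $r$ with $B=B_r$. Since $\lambda(\sigma_0)=1$, we obtain by induction
$$\lambda(\sigma_r)\geq\prod_{p=1}^r\big(1-2B_p^{-1/2}\big)^3\geq 1-12B_1^{-1/2}\geq1-\epsilon,$$
provided $B_1$ is large. Let $v\in V_b=C(\sigma_0)$. By Lemma \ref{transport}, the vector $T_r\cdots T_1v$ belongs to $C(\sigma_r)\subset Z(\sigma_r)$. Hence, by (\ref{defg}),
$$|N(g_rv-h_r)|=\frac{|N(T_r\cdots T_1v)|}{Q(\sigma_r)}\geq1-\epsilon.$$
Letting $r\rightarrow\infty$ proves part (1).

Part (2) follows from Lemmas \ref{separation} and \ref{generic}, with $\phi=g$ and $\delta_r$ a constant multiple of $1/B_r$.

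For part (3), let $\nu$ be the image of the measure of $\Omega$ under $\pi\circ g$, and put $\rho_r=1/(8B_r^4)$. Let $U$ be a closed set of diameter $\rho$, with $\rho_{r+1}\leq\rho<\rho_r$. By Lemma \ref{separation}, all the $\omega$ with $\pi(g(\omega))\in U$ have the same first $r$ terms. As $\rho_{r+1}=2^{-11}B_r^{-20}$, we get
$$\nu(U)\leq 1/B_r\leq 2\rho^{1/20}.$$
By the mass distribution principle, every set of full $\nu$-measure has Hausdorff dimension at least $1/20$. \qed

\subsection{End of the proof of Theorem \ref{main}}

Apply Proposition \ref{construction} with $\mathcal E$ the set of all ordered pairs of distinct indices, so that $H=G$, and with $\tau=0$. By part (1), every $g(\omega)$ satisfies (\ref{mainineq}). Each of the countably many subvarieties making up $W$ lies in the zero set of a polynomial not vanishing identically on $G$. By part (2), the set $S$ of those $\omega$ for which $g(\omega)\notin W$ has full measure.

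The map $\pi$ is smooth and left $A$-invariant, so it factors through a locally Lipschitz map defined on an open subset of $A\backslash G$. By part (3), the image of $g(S)$ in $A\backslash G$ has dimension at least $1/20$. \qed

\section{Proof of Theorem \ref{orbits}}\label{prooforbits}

We combine Theorem \ref{main} with two lemmas. The first one also follows from \cite{sha}, but it has a short direct proof.

\begin{lem}\label{notdense}
Let $n\geq3$ and $g\in G$. If $|N(gv)|\geq1/2$ for all $v\in V_2$, then the $A$-orbit of $g\Z^n$ is not dense.
\end{lem}

\begin{proof}
Let $Y$ be the set of $f\in G$ for which there is a class of $\Z^n$ modulo $2\Z^n$ on which $|N(fv)|\geq1/2$. It is a finite union of closed sets, it satisfies $AY\Gamma=Y$, and it contains $g$. So it suffices to show that $Y\neq G$.

Let $f\in G$ be a scalar multiple of the map
$$v\mapsto(v_1,\ v_2,\ v_1+v_2+2v_3,\ v_4,\dots,v_n).$$
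A class in which $v_1$ is even contains a vector with $v_1=0$, and likewise for $v_2$. A class in which both are odd contains a vector with $v_1=-v_2-2v_3$. Thus $N(fv)$ vanishes somewhere on each class, and $f\notin Y$.
\end{proof}

For the second lemma we need a theorem of Margulis \cite[Appendix]{tw}: if the map $a\mapsto ag\Gamma$ from $A$ to $G/\Gamma$ is proper, then $g=df$ with $d$ a diagonal matrix and $f$ a matrix with rational entries.

\begin{lem}\label{regular}
There is a countable union $W_0$ of proper subvarieties of $G$ such that, for $g\notin W_0$, the $A$-orbit of $g\Z^n$ is dense if it is regular.
\end{lem}

\begin{proof}
A subalgebra of $\mathfrak{sl}(n,\R)$ containing the Lie algebra $\mathfrak a$ of $A$ is the sum of $\mathfrak a$ and of some root spaces, so there are finitely many of them. For each proper subalgebra $\mathfrak l\supset\mathfrak a$ and each noncentral $\gamma\in\Gamma$, consider the subvariety
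$$\{g\in G\;:\;{\bf Ad}(g\gamma g^{-1})\mathfrak l=\mathfrak l\}.$$
It is proper. Otherwise, since the conjugates of $\gamma$ generate $G$, the subalgebra $\mathfrak l$ would be a nonzero proper ideal of $\mathfrak{sl}(n,\R)$. Let $W_0$ be the union of these subvarieties and of the subvarieties $\{pg_{11}+p'g_{12}=0\}$, where $(p,p')\in\Z^2\setminus\{0\}$.

Let $g\notin W_0$ and $\Lambda=g\Z^n$. Suppose that $\overline{A\Lambda}=L\Lambda$ for a closed subgroup $L\neq G$ containing $A$. The stabilizer $L_\Lambda=L\cap g\Gamma g^{-1}$ normalizes the Lie algebra of $L$, so it is central in $G$, and in particular finite. Since $L\Lambda$ is closed, the orbit map $L/L_\Lambda\rightarrow L\Lambda$ is a homeomorphism. Hence $a\mapsto a\Lambda$ is proper on $A$. By the theorem of Margulis, $g_{11}$ and $g_{12}$ are linearly dependent over $\Q$. This contradicts $g\notin W_0$.
\end{proof}

Apply Theorem \ref{main} to $W\cup W_0$, with $b=2$ and $\epsilon=1/2$. The orbits obtained are not dense by Lemma \ref{notdense}, so they are not regular by Lemma \ref{regular}. This proves Theorem \ref{orbits}.

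\section{Proof of Theorem \ref{littlewood}}\label{prooflit}

Apply Proposition \ref{construction} with $n=m+\ell$ and $\mathcal E=\{(i,j):i\leq m<j\}$. Then $H$ is the group of block upper triangular matrices with diagonal blocks $I_m$ and $I_\ell$, and we may write
$$g(\omega)=\left[\begin{array}{cc}I_m&\Theta(\omega)\\0&I_\ell\end{array}\right]=\pi(g(\omega)).$$
There are countably many polynomials with rational coefficients. By part (2) of the proposition, the entries of $\Theta(\omega)$ are therefore algebraically independent over $\Q$ for all $\omega$ in a set $S$ of full measure. By part (3), the set $\Theta(S)$ has Hausdorff dimension at least $1/20$.

\begin{lem}\label{shift}
For every $\omega$ and $\tau$, the last $\ell$ coordinates of $h(\omega,\tau)$ are zero. For every $\omega$ and almost every $\tau$, the first $m$ coordinates are algebraically independent over the field generated by the entries of $\Theta(\omega)$.
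\end{lem}

\begin{proof}
The group $H$ fixes $\R^m\times\{0\}$ pointwise, so (\ref{recursion}) gives
$$h(\omega,\tau)=\sum_{r\geq1}c_r{\bf e}_{i_r}\in\R^m\times\{0\}.$$
We regard it as a vector of $\R^m$. Fix $\omega$, and suppose that $\tau$ and $\tau'$ first differ at the index $r$. The first $r-1$ terms of the two series agree, and the values of $t$ at step $r$ differ by exactly $D$. By (\ref{defs}) and (\ref{small}), the difference $s$ between the two values of $c_r$ satisfies $1/(2B_r^2)\leq|s|\leq1/B_r$. By (\ref{tail}),
$$h(\omega,\tau')=h(\omega,\tau)+s\,{\bf e}_{i_r}+O(|s|/B_r).$$
So Lemma \ref{generic} applies, in $\Bsl(m+1,\R)$ and with the pairs $(i_r,m+1)$, to
$$\phi(\tau)=\left[\begin{array}{cc}I_m&h(\omega,\tau)\\0&1\end{array}\right].$$
It shows that a nonzero real polynomial in $m$ variables vanishes at $h(\omega,\tau)$ only for a null set of $\tau$. The field in the statement is countable, and the lemma follows.
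\end{proof}

To prove part (1) of the theorem, take $b=2$. Let $\omega\in S$ and $\Theta=\Theta(\omega)=(\theta_{ij})$. Choose $\tau$ as in Lemma \ref{shift}, let $\beta_1,\dots,\beta_m$ be the first $m$ coordinates of $h(\omega,\tau)$, and put
$$\gamma_i=\frac12\Big(1+\beta_i+\sum_{j=1}^\ell\theta_{ij}\Big).$$
The entries of $\Theta$ and $\gamma$ are algebraically independent over $\Q$. For $p\in\Z^m$ and $a\in\Z^\ell$, the vector
$$v=(-2p_1-1,\dots,-2p_m-1,\ 2a_1-1,\dots,2a_\ell-1)$$
belongs to $V_2$. The coordinates of $g(\omega)v-h(\omega,\tau)$ are the numbers $2(\Theta_ia-\gamma_i-p_i)$ and $2(a_j-\frac12)$. Taking for $p_i$ an integer nearest to $\Theta_ia-\gamma_i$, we obtain (\ref{litineq}) from part (1) of Proposition \ref{construction}.

To prove part (2), take $\ell=1$, $\tau=0$ and the given value of $b$. For $\omega\in S$, put $\alpha_i=(1+\theta_{i1})/b$. The vectors $\alpha$ so obtained have algebraically independent coordinates, and they form a set of dimension at least $1/20$. If $b$ does not divide $a$ and $p\in\Z^m$, then
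$$v=(a-bp_1,\dots,a-bp_m,\ a)$$
belongs to $V_b$. The coordinates of $g(\omega)v$ are the numbers $b(a\alpha_i-p_i)$ and $a$. Part (1) of Proposition \ref{construction} gives $b^m|a|\prod_i|a\alpha_i-p_i|\geq1-\epsilon$ for every $p$, which is the required inequality. \qed

\end{document}
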